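\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\f}{\mathfrak}
\newcommand{\ep}{\epsilon}
\newcommand{\leg}[2]{\Big(\frac{#1}{#2}\Big)}
\newcommand{\hs}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\title{Spins of prime ideals and automorphic forms on $\GL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assuming a conjecture on short character sums, Koymans and Milovic showed that a spin attached to an automorphism of order $4$ of $\Q(\zeta_8,\sqrt{1+i})$ oscillates over the prime ideals of norm up to $X$, with a saving of at most $X^{1/6400}$. For all their spins we prove the unconditional bound $X^{34/35+\ep}$, and $X^{19/20+\ep}$ for smoothed sums. This is the dihedral case of an estimate that allows twists by cusp forms on $\GL_2$. As a consequence, the $16$-rank of the class group of $\Q(\sqrt{-p})$ is uncorrelated with the Hecke eigenvalues of every holomorphic newform, and it is equidistributed, given the $8$-rank, among the primes $x^2+ny^2$.
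\end{abstract}

\section{Introduction}
The spin of a prime ideal, introduced by Friedlander, Iwaniec, Mazur, and Rubin \cite{FIMR}, is the quadratic residue symbol formed from a generator and one of its conjugates. Koymans and Milovic \cite{KM} studied it in the dihedral octic field
\[
M=\Q(\zeta_8,\sqrt{1+i}),
\]
which has class number one. Let $r\in\Gal(M/\Q)$ have order $4$. For odd $\alpha\in\OO_M$ and $\sigma\in\Gal(M/\Q)$ put $[\alpha]_\sigma=(\sigma(\alpha)/\alpha)_M$. Let $F$ be any positive even integer, and let $\psi:(\OO_M/F\OO_M)^\times\to\C$ be invariant under multiplication by squares of units. Define
\[
s_{(\alpha)}=\frac1{16}\sum_{u\in\OO_M^\times/(\OO_M^\times)^2}\psi(u\alpha)[u\alpha]_r
\]
if $(\alpha,F)=1$, and $s_{(\alpha)}=0$ otherwise. For a particular $F$, the main theorem of \cite{KM} says that $\sum_{\N\f p\le X}s_{\f p}\ll X^{1-\delta/400}$, provided that real character sums of modulus $q$ and length $q^{1/8}$ are $O(q^{1/8-\delta})$. Even square-root cancellation would only give $\delta=1/16$.

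We remove the hypothesis and improve the exponent. Throughout, $V$ is a fixed smooth function with compact support in $(0,\infty)$.

\begin{theorem}\label{T1}
For all $F$ and $\psi$, all $\ep>0$ and all $X\ge2$, we have
\[
\sum_{\N\f p\le X}s_{\f p}\ll_{\psi,\ep}X^{\frac{34}{35}+\ep},
\qquad
\sum_{\f p}s_{\f p}V\Big(\frac{\N\f p}{X}\Big)\ll_{\psi,V,\ep}X^{\frac{19}{20}+\ep},
\]
where $\f p$ runs over the prime ideals of $\OO_M$.
\end{theorem}

In particular, Theorems 2 and 3 of \cite{KM}, on class numbers of $\Q(\sqrt{-p})$ and $\Q(\sqrt{2p})$, hold unconditionally with error term $O(X^{-1/35+\ep})$.

Seen from $K=\Q(\zeta_8)$, the factor $\psi$ is a combination of dihedral automorphic forms on $\GL_2$. Our proof does not need the forms to be dihedral. To state the resulting extension, write $h(-4p)$ for the class number of $\Q(\sqrt{-p})$ when $p\equiv1\bmod4$, and put
\[
e_p=\begin{cases}1&\text{if }p\equiv1\bmod 4\text{ and }h(-4p)\equiv0\bmod16,\\
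-1&\text{if }p\equiv1\bmod 4\text{ and }h(-4p)\equiv8\bmod16,\\0&\text{otherwise.}\end{cases}
\]

\begin{theorem}\label{T2}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_1$ or $\GL_2$ over $K$ that satisfies the Ramanujan conjecture at its unramified primes. Then
\[
\sum_{\N\f p\le X}\lambda_\pi(\f p)e_{\N\f p}\ll_{\pi,\ep}X^{\frac{34}{35}+\ep},
\qquad
\sum_{\f p}\lambda_\pi(\f p)e_{\N\f p}V\Big(\frac{\N\f p}{X}\Big)\ll_{\pi,V,\ep}X^{\frac{19}{20}+\ep},
\]
where $\f p$ runs over the prime ideals of degree one of $\OO_K$.
\end{theorem}

\begin{theorem}\label{T3}
We have $\sum_{p\le X}c(p)e_p\ll_{c,\ep}X^{34/35+\ep}$ in each of the following cases.
\begin{enumerate}
\item[(i)] $c(p)$ is the normalized Hecke eigenvalue of a holomorphic newform of any weight, level and character.
\item[(ii)] $c(p)$ is a function of the Frobenius class of $p$ in a finite Galois extension $E/\Q$ such that $\Gal(EK/K)$ has an abelian subgroup of index at most $2$.
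\end{enumerate}
\end{theorem}

\section{Discussion of results}
\subsection{Earlier estimates}
The closest earlier work is that of Koymans \cite{Koy}, who proved an unconditional power saving for $\sum_{p\le X}e_p$. This corresponds to one choice of $\psi$, and the saving is $X^{1/25000}$. Milovic \cite{Mil} obtained the same saving for the twist that occurs in the negative Pell equation. Both arguments take place in $K$ and allow congruence conditions in $K$; a general $\psi$ is not of that kind. The theorem of Koymans and Milovic \cite{KMjoint} on products of spins in Galois fields again assumes a conjecture on short character sums.

\subsection{Governing fields}
Cohn and Lagarias \cite{CL} conjectured that the $16$-rank of the class group of $\Q(\sqrt{-p})$ is determined by the Frobenius class of $p$ in a fixed number field. This was disproved conditionally in \cite{KMjoint}. Theorem~\ref{T3}(ii) shows unconditionally that no field $E$ of the stated kind is a governing field. Indeed, $e_p$ would otherwise be constant and non-zero on the primes that split completely in $EM$, and zero on the other primes that split completely in $E$.

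The theorem covers the ring class fields of all quadratic orders. Thus, for every $n\ge1$, half of the primes $p=x^2+ny^2$ with $e_p\ne0$ satisfy $16\mid h(-4p)$.

\subsection{The method and its limits}
We first show that, up to a function of $\alpha$ modulo a power of $2$, the spin $[\alpha]_r$ is a Jacobi symbol $[w]$ in the two coordinates of $w=\N_{M/K}\alpha$ over $\Z[\sqrt{-2}]$. This is an analogue of the Jacobi--Kubota symbol of Friedlander and Iwaniec \cite{FI}. Related cancellations between residue symbols occur in \cite{Koy,Mil}.

The symbol $[w]$ is the multiplier of a theta function $\Theta$, as in Kubota's work \cite{Kub}. By averaging $\Theta(q\,\cdot)$ over primes $q$, we approximate $[w]$ in mean square by a combination of multiplicative characters to these moduli. The functional equation of $\pi$ then shortens the sums of type I, and the quadratic large sieve bounds what is left. The idea of choosing the moduli freely at the price of a mean square error comes from Jutila's circle method \cite{Jut}. The character sums that arise resemble the Jacobi-twisted sums of \cite[Sections 11--14]{FI}.

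We do not expect our exponents to be optimal, and we do not reach arbitrary Frobenius conditions. The moduli $q$ must have norm greater than $X^{1/3}$ in $\Z[\sqrt{-2}]$, which is exactly where a functional equation of degree $3$ over $K$ stops shortening the sum.

\section{Preliminaries}
The value of $\ep>0$ may change from line to line. We write $\N$ for the absolute norm in $K$ or $M$.

\subsection{The fields}\label{fields}
Fix $M\subset\C$ and $\zeta_8=e^{2\pi i/8}$. Put $k=\Q(\sqrt{-2})$ and $R=\Z[\sqrt{-2}]$. Then $\Gal(M/k)=\langle r\rangle$, and $K$ is the fixed field of $r^2$. Let $s$ generate $\Gal(M/\Q(i,\sqrt{1+i}))$. By \cite[Section 3.1]{KM}, every subfield of $M$ has class number one, $2$ is totally ramified in $M$, and no odd prime ramifies. We shall use that
\begin{equation}\label{units}
\N_{M/K}(\OO_M^\times)=\OO_K^\times .
\end{equation}
Indeed, the Herbrand quotient of $\OO_M^\times$ for $M/K$ is $1/2$. Its $H^1$ is the group of invariant ideals of $M$ modulo ideals of $K$, which has order $2$. So $\widehat H^0$ is trivial.

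For $w\in K$ write $w'=r(w)$, so that $\N w=|ww'|^2$. With $\varpi=1+\zeta_8$ we have
\[
\OO_K=R\oplus R\varpi,\qquad \varpi\varpi'=\sqrt{-2},\qquad\varpi+\varpi'=2+\sqrt{-2},\qquad\varpi-\varpi'=\sqrt2 .
\]
We identify $w=u+v\varpi$ with the row $(v,u)\in R^2$ and put $\|w\|^2=|u|^2+|v|^2$. There are $O(X)$ non-zero $w$ with $\|w\|^4\le X$. The element $w$ is odd if and only if $u$ is. We call $w$ \emph{primitive} if $u$ and $v$ are coprime; for odd $w$ this means $(w,w')=1$.

\subsection{Quadratic reciprocity and the Jacobi--Kubota symbol}
For a subfield $E$ of $M$ and $a,b\in\OO_E[\frac12]$ with $b\ne0$, let $(a/b)_E$ be the quadratic residue symbol modulo the odd part of $b$. Let $\hs{a,b}_E$ be the Hilbert symbol at the prime above $2$. Elements congruent to $1$ modulo $8$ are squares at this prime. If $E$ is totally complex and $ab\ne0$, Hilbert reciprocity gives
\[
\leg ab=\hs{a,b}\leg ba .
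\]
If $E\subset E'$, $x\in\OO_{E'}[\frac12]$ and $y\in\OO_E[\frac12]$, then $(x/y)_{E'}=(\N_{E'/E}x/y)_E$ and $(y/x)_{E'}=(y/\N_{E'/E}x)_E$. We use these rules without further comment. The next lemma is a form of Kubota's cocycle relation.

\begin{lemma}\label{linear}
Let $a,b,c,d,x,y\in R$, and put $\Delta=ad-bc$, $A=ax+by$, $B=cx+dy$. Suppose that $cyB\Delta\ne0$ and that $(c,\Delta)=(x,y)=1$ in $R[\frac12]$. Then
\[
\leg AB=\hs{cB,yB}\leg xy\leg dc\leg\Delta B .
\]
\end{lemma}
\begin{proof}
Let $e=(c,y)$ and write $c=ec_1$, $y=ey_1$, $B=eB_1$. Since $(c,d)=1$, the elements $c_1$, $y_1$ and $B_1=c_1x+dy_1$ are pairwise coprime. We have $A\equiv ax\bmod e$ and $c_1A=aB_1-\Delta y_1$. Hence
\[
\leg AB=\leg{ax}e\leg{-\Delta c_1y_1}{B_1}
=\hs{c_1B_1,y_1B_1}\leg{ax}e\leg\Delta{B_1}\leg d{c_1}\leg x{y_1},
\]
by reciprocity for the three pairs and $\hs{-1,B_1}=\hs{B_1,B_1}$. Finally $(a/e)=(d\Delta/e)$.
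\end{proof}

For odd $w=u+v\varpi\in\OO_K$ define
\[
[w]=\leg vu_k .
\]
This vanishes unless $w$ is primitive. The following is the analogue of \cite[Lemma 20.1]{FI}.

\begin{lemma}\label{mult}
For odd $w,z\in\OO_K$ we have $[wz]=\varepsilon(w,z)[w][z](z/w')_K$, where $\varepsilon(w,z)=\pm1$ depends only on $w$ and $z$ modulo $64$.
\end{lemma}
\begin{proof}
We may assume that $w=w_0+w_1\varpi$ and $z=z_0+z_1\varpi$ are primitive. Suppose that $w_1\ne0$. Apply Lemma~\ref{linear} to multiplication by $w$, with $(x,y)=(z_1,z_0)$, $c=-\sqrt{-2}\,w_1$, $d=w_0$ and $\Delta=ww'$. Here $B=w_0z-z_1\varpi w'$, so
\[
\leg B\Delta_k=\leg B{w'}_K=\leg{w_0}\Delta_k\leg z{w'}_K .
\]
Since $\Delta\equiv\sqrt{-2}\,w_1^2\bmod w_0$, we obtain the formula with
\[
\varepsilon(w,z)=\hs{c,w_0z_0B}\hs{B,z_0B}\hs{-1,w_0}\hs{\Delta,w_0B}.
\]
All entries except $c$ are odd. If $8\mid c$, the first factor is $1$, because $B\equiv w_0z_0\bmod c$. Otherwise $c\bmod64$ determines the local square class of $c$. If $w_1=0$, then $w=\pm1$ and the same formula holds without the first factor.
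\end{proof}

\subsection{The quadratic large sieve}
Let $E$ be $k$ or $K$. Let $a$ and $b$ run over odd elements of $\OO_E$ of norms at most $A$ and $B$, with boundedly many generators of each ideal. Goldmakher and Louvel \cite[Theorem 1.1]{GL}, extending Heath-Brown \cite{HB}, proved that
\begin{equation}\label{LS1}
\sum_{a\text{ squarefree}}\Big|\sum_{b\text{ squarefree}}y_b\leg ba\Big|^2\ll(AB)^\ep(A+B)\sum_b|y_b|^2 .
\end{equation}
(The characters of \cite[Section 2]{GL} agree with these symbols up to finitely many characters ramified only at $2$.) Extracting square factors from $a$ and $b$, we deduce for $|x_a|,|y_b|\le1$ that
\begin{equation}\label{LS2}
\sum_a\sum_bx_ay_b\leg ba\ll(AB)^{\frac12+\ep}(A+B)^{\frac12}.
\end{equation}

\subsection{Automorphic forms}
Fix $\pi$ on $\GL_d$ as in Theorem~\ref{T2}, with $d\in\{1,2\}$. Let $F$ be divisible by $64$ and by the ramified primes of $\pi$. Let $L^F(s,\pi)=\sum\lambda(\f n)\N\f n^{-s}$ be the $L$-function without its Euler factors at $F$. We need three standard facts; see \cite{JL}.

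\begin{enumerate}
\item[(A1)] We have $|\lambda(\f n)|\le\tau(\f n)$, and $\lambda(\f{mn})=\sum_{\f k\mid(\f m,\f n)}\kappa(\f k)\lambda(\f m/\f k)\lambda(\f n/\f k)$ with $|\kappa|\le1$.
\item[(A2)] Let $q\nmid F$ be a prime of $R$ that is inert in $K$. Let $\chi$ be a unitary Hecke character of $K$ of modulus $Fq$, ramified at $q$, with archimedean parameters bounded by $Z\ge1$. Then $L^F(s,\pi\otimes\chi)$ is entire and equals $\gamma(s)\overline{L^F(1-\bar s,\pi\otimes\chi)}$. The factor $\gamma$ is holomorphic for $\Re s\le\frac12$ and has modulus $1$ on $\Re s=\frac12$. For $A\ge0$,
\[
\gamma(-A+iy)\ll_A\big(|q|(Z+|y|)\big)^{4d(A+\frac12)}.
\]
\item[(A3)] Let $d=2$, let $\chi_F$ be a character of $(\OO_K/F)^\times$, and let $W$ be smooth with compact support in $K_\infty^\times=(\C^\times)^2$. Uniformly in $C>0$ and in the additive characters $\phi$ of $\OO_K$,
\[
\sum_{c\in\OO_K}\lambda(c)\chi_F(c)W(c/C^{1/4})\phi(c)\ll C^{1/2}.
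\]
\end{enumerate}
The last is Wilton's bound. The sum divided by $C^{1/2}$ is a value of the cusp form with Kirillov functions $\N(x)^{1/2}W(x)$ at infinity and $\chi_F$, supported on units, at $F$, and this cusp form is bounded.

\subsection{Vinogradov's method}\label{vino}
Fix a smooth compactly supported $\omega_0$ such that $\omega(w)=\omega_0(\log|w/w'|)$ satisfies $\sum_{u\in\OO_K^\times}\omega(uw)=1$. Fix a unitary character $\nu$ of $K_\infty^\times$ and a class $w_0\in(\OO_K/F)^\times$. For non-zero ideals $\f n$ of $\OO_K$ put
\[
a_{\f n}=\sum_{(w)=\f n,\ w\equiv w_0\bmod F}\omega(w)\nu(w)[w].
\]
Implied constants may depend on $\pi,F,\nu,V$ and $\ep$. All three theorems follow from the next result.

\begin{prop}\label{main}
With $\f p$ running over the prime ideals of $\OO_K$, we have
\[
\sum_{\N\f p\le X}\lambda(\f p)a_{\f p}\ll X^{\frac{34}{35}+\ep},\qquad
\sum_{\f p}\lambda(\f p)a_{\f p}V\Big(\frac{\N\f p}X\Big)\ll X^{\frac{19}{20}+\ep}.
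\]
\end{prop}

Enlarging $F$ removes finitely many primes and splits the class $w_0$ into finitely many classes. So we may assume that
\begin{equation}\label{bigF}
\sum_{n\in R\setminus\{\pm1\},\ (n,F)=1}\tau_4(n\OO_K)|n|^{-5/2}\le\frac12,
\end{equation}
where $\tau_4$ counts factorizations into four ideals. For a function $b$ on ideals and a real number $t$, put
\[
S(b;X)=\sum_{\f n}b(\f n)a_{\f n}V(\N\f n/X)\N\f n^{it},\qquad T=1+|t|.
\]

\begin{prop}\label{typeI}
Let $|\alpha|\le1$ be supported on ideals of norm at most $D$, and put $P=DT^4$. Then
\[
S(\alpha*\lambda;X)\ll X^\ep\big(X^{\frac{13}{14}}P^{\frac3{14}}+X^{\frac78}P^{\frac9{16}}\big).
\]
\end{prop}

\begin{prop}\label{typeII}
Let $|\alpha|,|\beta|\le1$ be supported on ideals of norm at least $Y$. Then $S(\alpha*\beta;X)\ll X^{1+\ep}Y^{-1/2}$, uniformly in $t$.
\end{prop}

\begin{proof}[Deduction of Proposition~\ref{main}]
Let $\Lambda$ and $\mu$ be the coefficients of $-(L^F)'/L^F$ and $1/L^F$. Both are $O(\N\f n^\ep)$. For $Y\le X^{1/4}$ we use Vaughan's identity
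\[
\Lambda=\Lambda_{\le Y}+\mu_{\le Y}*(\lambda\log\N)-\mu_{\le Y}*\Lambda_{\le Y}*\lambda+\mu_{>Y}*\Lambda_{>Y}*\lambda .
\]
Apply Proposition~\ref{typeI} to the second term, writing $\log\N\f c=\log\N(\f{dc})-\log\N\f d$. Apply it also to the part of the third term in which $\mu_{\le Y}*\Lambda_{\le Y}$ is restricted to norms at most $Y$. Proposition~\ref{typeII} covers the rest, and so
\begin{equation}\label{vaughan}
S(\Lambda;X)\ll X^\ep\big(XY^{-\frac12}+X^{\frac{13}{14}}(YT^4)^{\frac3{14}}+X^{\frac78}(YT^4)^{\frac9{16}}\big).
\end{equation}
Higher prime powers contribute $O(X^{1/2+\ep})$. By Mellin inversion in $t$ we may insert any further smooth weight, such as $1/\log\N\f n$. The choice $Y=X^{1/10}$ gives the smooth bound.

For the sharp bound, smooth the interval $(X/2,X]$ over ranges of length $X/T_0$, at a cost of $O(X/T_0)$. Mellin inversion gives \eqref{vaughan} with $T=T_0$. Take $T_0=X^{1/35}$ and $Y=T_0^2$, and sum over dyadic intervals.
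\end{proof}

\section{Sums of type I}
Let $Q$ be large. The rational primes $p\equiv3\bmod8$ split in $k$ into primes that are inert in $K$. We can therefore choose a set $\QQ$ of $\gg Q/\log Q$ prime elements $q\nmid F$ of $R$ that are inert in $K$, lie in one class modulo $8$, and satisfy $Q<|q|^2\le2Q$. Put $\chi_q=(\cdot/q)_k$. Let $\XX_q$ be the set of the $|q|^2+1$ characters of $(\OO_K/q)^\times$ that restrict to $\chi_q$ on $R$, extended by zero. They form an orthogonal basis of the space of functions $G$ on $\OO_K/q$ satisfying
\begin{equation}\label{homog}
G(nw)=\chi_q(n)G(w)\qquad(n\in R).
\end{equation}
Let $\XX$ be the union of the $\XX_q$.

\subsection{Approximating the symbol by characters}
\begin{lemma}\label{theta}
There is a function $g$ on the odd elements of $\OO_K$ with the following properties.
\begin{enumerate}
\item[(i)] On each odd class modulo $64$ we have $g(w)=\|w\|\sum_{\xi\in\XX}c(\xi)\xi(w)$, where $\sum|c(\xi)|^2\ll Q^{-3/2}\log Q$.
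\item[(ii)] For odd $n\in R$ and odd primitive $w$ we have $g(nw)=|n|[w](\rho_n(w)+E_n(w))$. Here $|\rho_n|\le1$, $\rho_1=1$, and $\rho_n(w)$ depends only on $n$ and on $w\bmod8$. Uniformly in $n$ and $X>0$,
\[
\sum_{\|w\|^4\asymp X}|E_n(w)|^2\ll X^{3/2}Q^{-3/2}\log Q .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $e(z)=\exp(2\pi i\,\Im z/\sqrt2)$; the functions $e(mz)$ with $m\in R$ are the characters of $\C/R$. On hyperbolic space $\{\mathbf p=(z,y):z\in\C,\ y>0\}$ define
\[
\Theta(\mathbf p)=y^{1/2}\sum_{l\in R}e(l^2z)\exp(-\sqrt2\pi|l|^2y).
\]
This is the classical theta function of $k$; see \cite{Kub,Weil}. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(R)$ with $64\mid c$, it satisfies
\begin{equation}\label{law}
\Theta(\gamma\mathbf p)=\vartheta(d)\leg cd\Theta(\mathbf p),
\end{equation}
where $|\vartheta(d)|=1$, $\vartheta(1)=1$, and $\vartheta(d)$ depends only on $d\bmod8$. (Letting $\mathbf p=(0,y)$ with $y\to0$ identifies the multiplier with the Gauss sum $|d|^{-1}\sum_{l\bmod d}e(bl^2/d)$.) Its expansions at the cusps give
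\begin{equation}\label{growth}
|\Theta(\mathbf p)|^2\ll\max_{\gamma\in\SL_2(R)}y(\gamma\mathbf p).
\end{equation}

For odd primitive $w=u+v\varpi$, choose $\gamma_w\in\SL_2(R)$ with bottom row $(v,u)$ and upper right entry $b_w\ne0$. Put $\mathbf p_w=\gamma_w(0,1)=(z_w,y_w)$, so that $y_w=\|w\|^{-2}$. Write $q\mathbf p=(qz,|q|y)$, and define
\[
G_q(w)=[w]\,\Theta(q\mathbf p_w).
\]
Suppose that $\tilde w$ is also primitive and that $\tilde w\equiv nw\bmod64q$ with $n\in R$ odd. Then $\gamma_{\tilde w}\gamma_w^{-1}$ has bottom row $(c,d)\equiv(0,n)\bmod64q$. Lemma~\ref{linear} and the congruence $-b_wv\equiv1\bmod u$ give
\[
[\tilde w]=\hs{b_wud,u}\leg cd\leg u{b_w}=\hs{d,u}\leg cd[w].
\]
On the other hand, \eqref{law} for a matrix with bottom row $(c/q,d)$ gives
\[
\Theta(q\mathbf p_{\tilde w})=\vartheta(d)\leg cd\leg qd\Theta(q\mathbf p_w).
\]
The symbol $(c/d)$ cancels in the product, leaving
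\begin{equation}\label{Gq}
G_q(\tilde w)=\vartheta(n)\hs{n,uq}\chi_q(n)G_q(w).
\end{equation}
In particular $G_q$ is periodic modulo $64q$. Extend it to all odd elements by periodicity, and by zero on the multiples of $q$. Then \eqref{Gq} also holds for $\tilde w=nw$. Define
\[
g(w)=\frac{\|w\|}{\#\QQ}\sum_{q\in\QQ}|q|^{-1/2}G_q(w).
\]

On a fixed class modulo $64$, $G_q$ is a function modulo $q$ satisfying \eqref{homog}, as we see by taking $n\equiv1\bmod64$. By \eqref{growth}, $|G_q(w)|^2\ll|q|/\|\ell\|^2$, where $\ell$ is a shortest non-zero vector of $Rw+qR^2$. There are $|q|^2+1$ such lattices, each determined by its $\ell$, and $\|\ell\|^2\ll|q|$ by Minkowski's theorem. Since
\[
\sum_{0<\|\ell\|^2\ll|q|}\frac{|q|}{\|\ell\|^2}\ll|q|^2,
\]
the mean square of $G_q$ is $O(1)$. Expanding $G_q$ in the basis $\XX_q$ proves (i).

For (ii), insert the series for $\Theta$ into \eqref{Gq}. The term $l=0$ gives $\rho_n(w)$. The other terms give $E_n(w)=\pm\mathcal E(\mathbf p_w)$, where
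\[
\mathcal E(z,y)=\frac{\vartheta(n)}{\#\QQ}\sum_{q\in\QQ}\chi_q(n)\sum_{l\ne0}e(ql^2z)\exp(-\sqrt2\pi|ql^2|y).
\]
This function is harmonic for the Euclidean metric. So $|\mathcal E(\mathbf p_w)|^2$ is at most the mean of $|\mathcal E|^2$ over the Euclidean ball of radius $y_w/2$ about $\mathbf p_w$. These balls cover $(\C/R)\times(0,\infty)$ with bounded multiplicity, because $\SL_2(R)$ is discrete. The frequency $ql^2$ determines $q$ and $\pm l$, so Parseval's identity gives
\[
\sum_{\|w\|^4\asymp X}|\mathcal E(\mathbf p_w)|^2\ll X^{\frac32}\int_{y\asymp X^{-1/2}}\int_{\C/R}|\mathcal E|^2\,dz\,dy\ll\frac X{\#\QQ}\Big(\frac XQ\Big)^{\frac12}.\qedhere
\]
\end{proof}

\subsection{A mean value estimate}
\begin{lemma}\label{sieve}
Let $a:\OO_K\to\C$ satisfy $|a|\le1$ and be supported on $\|w\|^4\le N$. Suppose that $|\sum_wa(w)\phi(w)|\le A$ for every additive character $\phi$. Then
\[
\sum_{\xi\in\XX}\Big|\sum_wa(w)\xi(w)\Big|^2\ll(NQ)^\ep N\big(Q^2+N^{\frac12}Q^{\frac32}+A^2\big).
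\]
\end{lemma}
\begin{proof}
If $N\le Q$, open the square. The sum over $\XX_q$ is $O(Q)$, and it vanishes unless $q\mid\det(w,\tilde w)$. There are $O(N^{1+\ep})$ pairs of non-zero vectors with determinant zero. So the total is $O(Q^2N^{1+\ep}+QN^{2+\ep})$, which suffices.

Now let $N>Q$. The functions $\chi_q(\det(\cdot,\ell))$, for $\ell\in\mathbb P^1(R/q)$, form a second orthogonal basis of the space \eqref{homog}, with squared norms $|q|^4-|q|^2$. Each point of $\mathbb P^1(R/q)$ has a primitive representative with $\|\ell\|^4\ll Q$. It is therefore enough to bound, for dyadic $1\le B\ll Q$,
\[
\sum_{\substack{\ell\text{ primitive}\\\|\ell\|^4\asymp B}}\ \sum_{q\in\QQ}\Big|\sum_{m\ne0}a_\ell(m)\chi_q(m)\Big|^2,
\qquad a_\ell(m)=\sum_{\det(w,\ell)=m}a(w).
\]
Put $H=(NB)^{1/2}$ and $J=(N/B)^{1/2}\gg1$. Then $|m|^2\ll H$ and $a_\ell(m)\ll J$. We claim that
\begin{equation}\label{lines}
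\sum_\ell\sum_m|a_\ell(m)|^2\ll BN+JA^2 .
\end{equation}
If $C_0$ is a large constant, then
\[
\sum_m|a_\ell(m)|^2\ll\frac1J\sum_w\Big|\sum_{x\in R,\ |x|^2\le C_0J}a(w+x\ell)\Big|^2,
\]
since each line contains $\gg J$ points $w$ for which the inner sum is complete. Sum the right side over all $\ell\in R^2$ with the weight $\exp(-\|\ell\|^2/\sqrt B)$, and open the square. The terms $x_1=x_2$ give $O(BN)$. By Parseval's identity, a pair $x_1\ne x_2$ gives
\[
\frac1J\int\Big|\sum_wa(w)\phi(w)\Big|^2\sum_\ell e^{-\|\ell\|^2/\sqrt B}\phi\big((x_1-x_2)\ell\big)\,d\phi\le\frac{A^2}J,
\]
because the sum over $\ell$ is non-negative, by Poisson summation, and has mean $1$. This proves \eqref{lines}.

Write $m=m_0n^2$ with $m_0$ squarefree, and restrict to a dyadic range $|n|^2\asymp U$. By Cauchy's inequality in $n$ and \eqref{LS1}, this range contributes
\[
\ll(NQ)^\ep\,U\Big(Q+\frac H{U^2}\Big)\sum_\ell\sum_{m:\,|n|^2\asymp U}|a_\ell(m)|^2 .
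\]
If $U\le H/Q$, then \eqref{lines} bounds this by $(NQ)^\ep H(BN+JA^2)$. If $U>H/Q$, we use $a_\ell(m)\ll J$ for the $O(H/U)$ values of $m$, and get $(NQ)^\ep QBHJ^2$. Both bounds are acceptable, since $HJ=BJ^2=N$ and $H\ll(NQ)^{1/2}$.
\end{proof}

We work with a slightly larger class of sequences than in Proposition~\ref{typeI}. Call $b$ a \emph{$D$-sequence} if $b=\alpha*\lambda$, where $|\alpha|\le1$ and $\alpha$ is supported on ideals $\f{jd}$ coprime to $F$, with $\f j$ fixed and $\N\f d\le D$. Our estimates will be uniform in $\f j$. Put
\[
\beta(w)=\mathbf 1_{w\equiv w_0\bmod F}\,b(w)\omega(w)\nu(w)V(\N w/X)\N w^{it},
\]
so that $S(b;X)=\sum_w\beta(w)[w]$. The function $\beta$ is $O(X^\ep)$ and is supported on $\|w\|^4\asymp X$.

\begin{lemma}\label{dual}
If $b$ is a $D$-sequence and $P,Q\le X$, then
\[
\Phi:=\sum_{\xi\in\XX}\Big|\sum_w\frac{\|w\|}{X^{1/4}}\beta(w)\xi(w)\Big|^2\ll X^\ep\big(XQ^2+X^{\frac12}Q^{\frac72}P+Q^4P^3\big).
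\]
\end{lemma}
\begin{proof}
We may assume that $\N\f d\asymp D_1\le D$ and that $X_1=X/\N\f j\gg1$. Errors $O(X^{-100})$ will be omitted.

On the support of $V(\N w/X)$, the weight $\|w\|X^{-1/4}\omega(w)\nu(w)$ is a unimodular constant times a fixed smooth compactly supported function of $w/X^{1/4}\in K_\infty^\times$. Sum over the generators of each ideal and apply Fourier inversion on $((\OO_K/Fq)^\times\times K_\infty^\times)/\OO_K^\times$. This shows that the sum over $w$ attached to $\xi\in\XX_q$ is
\begin{equation}\label{mellin}
\ll\Big|\int_{(2)}\widetilde V(s)X_1^s\sum_{\f d}\frac{\alpha(\f{jd})\chi(\f d)}{\N\f d^{s-it}}\,L^F(s-it,\pi\otimes\chi)\,ds\Big|
\end{equation}
for some Hecke character $\chi=\chi_F\,\xi\,\chi_\infty$ with archimedean parameters $O(X^\ep)$. Here $\widetilde V$ is the Mellin transform of $V$, and $\chi_F$ and $\chi_\infty$ may depend on $\xi$.

Move the contour to the left, apply (A2), and split the dual series by a smooth dyadic partition $U(\N\f c/C)$. Moving further to the left, we may discard all pieces except those with
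\[
N:=CD_1\ll X^\ep(Q^2T^4)^dD^2/X_1 .
\]
For these we move to $s=\frac12+iy$, where $|\gamma|=1$, and restrict to $|y|\le X^\ep$. We take absolute values and replace the dual sum by its complex conjugate. For each $\f d$ choose a generator $\delta$ with $|\delta|\asymp|\delta'|$. Then \eqref{mellin} is
\[
\ll\sum_C\Big(\frac{X_1}N\Big)^{\frac12}\sup_{|y|\le X^\ep}\Big|\sum_wa(w)\xi(w)\chi_\infty(w)\N w^{-iy}\Big|,
\]
where
\[
a(w)=\chi_F(w)\N w^{it}\Big(\frac{\N w}N\Big)^{-\frac12}\sum_{\delta c=w}\alpha(\f j\delta)\lambda(c)\omega(c)U\Big(\frac{\N c}C\Big).
\]
This sequence is $O(X^\ep)$ and is supported on $|w|\asymp|w'|\asymp N^{1/4}$. It depends on $\xi$ only through the $O(1)$ choices of $\chi_F$. On its support, Fourier inversion writes $\chi_\infty(w)\N w^{-iy}$ as an integral of additive characters. The density has a majorant of mass $O(X^\ep)$ that is independent of $\xi$ and $y$. Hence
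\[
\Phi\ll X^\ep\max_{C,\chi_F,\phi}\frac{X_1}N\sum_{\xi\in\XX}\Big|\sum_wa(w)\phi(w)\xi(w)\Big|^2 .
\]

If $d=1$, the trivial bound gives $\Phi\ll X^\ep X_1NQ^2\ll X^\ep Q^4P^3$.

Let $d=2$. A fixed smooth cutoff on $K_\infty^\times$ times $\N(x)^{it}$ has a Fourier transform of bounded $L^2$-norm, concentrated in a four-dimensional ball of radius $O(T)$. Its $L^1$-norm is therefore $O(T^2)$. Applying (A3) for each $\delta$, we get
\[
\Big|\sum_wa(w)\phi(w)\Big|^2\ll(D_1C^{\frac12}T^2)^2\ll NP
\]
for all $\phi$. Lemma~\ref{sieve} now gives $\Phi\ll X^\ep X_1(Q^2+N^{1/2}Q^{3/2}+NP)$. The lemma follows from $N\ll X^\ep Q^4P^2/X_1$ and $X_1\le X$.
\end{proof}

\subsection{Proof of Proposition~\ref{typeI}}
Fix $D$ and $t$. Let $\mathcal S(X)$ be the supremum of $|S(b;X)|$ over all $D$-sequences $b$ and all classes $w_0$, and let $\mathcal B(X)$ be the bound in the proposition. We first show that
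\begin{equation}\label{recursion}
\mathcal S(X)\le O(\mathcal B(X))+\sum_{n\ne\pm1,\ (n,F)=1}|n|\,\tau_4(n\OO_K)\,\mathcal S(X/|n|^4).
\end{equation}
Choose
\[
Q=\min\big(X^{\frac37}P^{-\frac27},\ X^{\frac12}P^{-\frac34}\big),
\]
so that $\mathcal B(X)\asymp X^{5/4+\ep}Q^{-3/4}$. If $X$ is bounded or $Q\le X^{1/3}$, the trivial estimate suffices. Otherwise Lemma~\ref{dual} gives $\Phi\ll X^{2+\ep}$. By Lemma~\ref{theta}(i) and Cauchy's inequality,
\[
\sum_w\beta(w)g(w)\ll X^{\frac14+\ep}Q^{-\frac34}\Phi^{\frac12}\ll\mathcal B(X).
\]
Now write each element in this sum as $nw$, with $w$ primitive and $n\in R$ taken up to sign, and apply Lemma~\ref{theta}(ii). The terms $E_n$ contribute
\[
\ll X^\ep\sum_n|n|\,(X/|n|^4)^{\frac54}Q^{-\frac34}\ll\mathcal B(X).
\]
The term $\rho_1$ contributes $S(b;X)$. For $n\ne\pm1$, the variable $w$ lies in a fixed class modulo $F$, so $\rho_n(w)$ is constant. Also $\omega(nw)=\omega(w)$. Thus the contribution is at most $|n|$ times the absolute value of a sum $S(b(n\,\cdot);X/|n|^4)$.

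Sort the argument of $\alpha$ by its greatest common divisor $\f e$ with $n$. By (A1),
\[
b(n\f w)=\sum_{\f{ek}\mid n}\kappa(\f k)\lambda(n/\f{ek})\sum_{\substack{\f{akc}=\f w\\(\f a,n/\f e)=1}}\alpha(\f{ea})\lambda(\f c).
\]
Each inner sum is a $D$-sequence in $\f w$, with $\f{kj}/(\f j,\f e)$ in place of $\f j$. The absolute values of the coefficients add up to at most $\tau_4(n\OO_K)$. This proves \eqref{recursion}.

We have $\mathcal B(X/|n|^4)\le|n|^{-7/2}\mathcal B(X)$, and $\mathcal S(X)=0$ for small $X$. Induction over dyadic ranges of $X$, using \eqref{bigF}, gives $\mathcal S(X)\ll\mathcal B(X)$.\qed

\section{Sums of type II}
We prove Proposition~\ref{typeII}. Restrict the two ideals to dyadic ranges of norms $A,B\gg Y$ with $AB\asymp X$. Choose a generator $w$ of the first with $|w|\asymp|w'|$. The generators of the product that occur in $a_{\f n}$ are $wz$, where $z$ runs over boundedly many generators of the second.

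Fix $w$ and $z$ modulo $F$. Separate the variables in $\omega(wz)$ by Fourier inversion and in $V$ by Mellin inversion. By Lemma~\ref{mult}, what remains is a sum $\sum_w\sum_zx_wy_z(z/w')_K$ with bounded coefficients. By \eqref{LS2}, it is
\[
\ll X^{\frac12+\ep}(A+B)^{\frac12}\ll X^{1+\ep}Y^{-\frac12}.
\]
This completes the proofs of Propositions~\ref{typeII} and~\ref{main}.\qed

\section{Proof of Theorem~\ref{T1}}
For $\alpha\in M$ write $w(\alpha)=\N_{M/K}\alpha=u(\alpha)+v(\alpha)\varpi$ and $t(\alpha)=\mathrm{Tr}_{M/k}\alpha$. Let $\mathcal A$ be the set of odd $\alpha\in\OO_M$ coprime to $r(\alpha)$; equivalently, $w(\alpha)$ is odd and primitive. For $\alpha\in\mathcal A$ put
\[
\eta(\alpha)=[\alpha]_r[w(\alpha)]\in\{\pm1\}.
\]

\begin{prop}\label{identity}
There is an $m\ge6$ such that $\eta(\alpha)$ depends only on $\alpha\bmod2^m$.
\end{prop}
\begin{proof}
For any $\sigma\in\Gal(M/\Q)$, reciprocity gives
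\begin{equation}\label{spinmult}
[\alpha\beta]_\sigma=\hs{\sigma(\alpha),\beta}[\alpha]_\sigma[\beta]_\sigma\leg\beta{\sigma(\alpha)\sigma^{-1}(\alpha)}_M .
\end{equation}
For $\sigma=r$, the last factor is $(w(\beta)/w(\alpha)')_K$. By Lemma~\ref{mult}, if $\alpha\beta\in\mathcal A$ then
\begin{equation}\label{etamult}
\eta(\alpha\beta)=\eta(\alpha)\eta(\beta)\hs{r(\alpha),\beta}\,\varepsilon(w(\alpha),w(\beta)).
\end{equation}

Call an odd $\alpha$ \emph{generic} if $vt\ne0$ and no odd prime divides both $ut$ and $v$. We compute $\eta$ for such $\alpha$. Put $y=\alpha+r(\alpha)$. Then
\[
y+r^2(y)=t,\qquad y\,r^3(y)=\alpha t-\sqrt2\,v .
\]
Multiplying the second identity by its conjugate under $r^2$ gives $\N_{M/k}y\equiv ut^2\bmod v$. Hence
\[
\leg uv_k=\leg yv_M=\hs{v,y}\leg{\sqrt2\,\alpha t}y_M=\hs{\sqrt2\,\alpha vt,y}\,[\alpha]_r\leg{\N_{M/K}y}t_K .
\]
Here $4\N_{M/K}y=t^2-(1+i)c^2$ for some $c\in\OO_K[\frac12]$. The last symbol is non-zero, so it equals $(-(1+i)/t)_K=\hs{1+i,t}_K$. Thus for generic $\alpha$,
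\begin{equation}\label{generic}
\eta(\alpha)=\hs{u,v}_k\hs{\sqrt2\,\alpha vt,y}_M\hs{1+i,t}_K .
\end{equation}
Fix an odd $\alpha_0$ with $v(\alpha_0)t(\alpha_0)\ne0$. Choose $m\ge6$ so large that the right side of \eqref{generic} is defined and constant on $\alpha_0+2^m\OO_M$.

Let $\alpha_1\equiv\alpha_2\bmod2^m$ lie in $\mathcal A$. By \eqref{etamult} and \eqref{generic}, it is enough to find $\beta$ such that $\alpha_1\beta\equiv\alpha_0\bmod2^m$ and both $\alpha_j\beta$ are generic.

There is no obstruction at an odd prime $\f p$ of $R$. Indeed, since $w(\alpha_j)\not\equiv0\bmod\f p$, it suffices that
\[
\N_{M/k}(\beta)\,t(\alpha_1\beta)\,t(\alpha_2\beta)\not\equiv0\bmod\f p .
\]
This is a non-zero polynomial of degree $6$ in the four coordinates of $\beta$, so it has a non-zero value when $\#R/\f p>6$. Otherwise $\f p\mid3$. Then $\OO_M/\f p$ is a field, and we need only avoid two hyperplanes.

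Over $\C$, the form $\sqrt2\,v=\alpha\,r^2(\alpha)-r(\alpha)r^3(\alpha)$ is irreducible and does not divide $ut$. So the set $\mathcal Z$ of $\beta$ for which $ut$ and $v$ both vanish at some $\alpha_j\beta$ has codimension $2$. Choose $\beta_1\in\OO_M$ with $v(\alpha_1\beta_1)v(\alpha_2\beta_1)\ne0$. Let $\Sigma$ consist of the odd primes dividing three times this number. Choose $\beta_0$ satisfying the required conditions at $2$ and at $\Sigma$, such that the line $\beta_0+\C\beta_1$ misses $\mathcal Z$. This is possible because congruence classes are Zariski dense.

For $\beta=\beta_0+x\beta_1$ with $x\in R$, genericity can fail only at the prime divisors of two non-zero resultants. At each such odd prime outside $\Sigma$, choose $x$ to avoid the at most four roots of $v(\alpha_1\beta)v(\alpha_2\beta)$. Taking also $x\equiv0$ modulo $2^m$ and modulo the primes of $\Sigma$ gives the required $\beta$.
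\end{proof}

We may assume that $2^m\mid F$, and we may ignore the $O(X^{1/2})$ primes of degree greater than one. For a unit $u$ we have $[u\alpha]_r=\hs{r(u),\alpha}[\alpha]_r$. By Proposition~\ref{identity}, there is therefore a function $h$ on $(\OO_M/F)^\times$ such that
\[
s_{(\alpha)}=h(\alpha)[w(\alpha)]
\]
for every prime element $\alpha\nmid F$ of degree one. Every invertible class contains such primes, so $h$ is invariant under the units $u$ with $w(u)=1$. Hence $h$ is a linear combination of characters $\chi$ that are trivial on these units.

For each such $\chi$ there is a unitary character $\nu$ of $K_\infty^\times$ with $\chi(u)=\nu(w(u))$ on $\OO_M^\times$, because $\OO_K^\times$ is discrete in $K_\infty^\times$. Then $\Psi((\alpha))=\chi(\alpha)\bar\nu(w(\alpha))$ is a unitary Hecke character of $M$. Let $\f P=(\alpha)$ lie above the prime $\f p$ of $K$. By \eqref{units}, every generator of $\f p$ is the norm of a generator of $\f P$. Averaging over them shows that $s_{\f P}$ is a fixed linear combination of the quantities
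\[
\Psi(\f P)\sum_{(w)=\f p}\omega(w)\nu(w)[w].
\]
For $\f p$ split in $M$, the sum $\sum_{\f P\mid\f p}\Psi(\f P)$ is the Hecke eigenvalue at $\f p$ of the automorphic induction of $\Psi$ to $K$. At inert primes this eigenvalue is zero. By \cite[\S12]{JL}, the induction is either a sum of two unitary Hecke characters or a cuspidal representation of $\GL_2$ satisfying the Ramanujan conjecture. Theorem~\ref{T1} follows on summing Proposition~\ref{main} over $w_0$.\qed

\section{Proofs of Theorems~\ref{T2} and~\ref{T3}}
To leave room for a twist of degree two, we need a formula for $e_p$ whose congruence factor is defined over $K$.

\begin{prop}\label{descent}
There are an integer $m'$ and a function $\varphi$ on $(\OO_K/2^{m'})^\times$ such that $e_p=\varphi(w)[w]$ for every $w\in\OO_K$ of odd prime norm $p$.
\end{prop}
\begin{proof}
We have $e_p\ne0$ exactly when $p$ splits completely in $M$. In that case the criterion of Bruin and Hemenway \cite{BH}, in the form given in \cite[Section 6]{KM}, states that
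\[
e_p=\leg{\sqrt{1+i}}\alpha_M\prod_{\sigma\in I}[\alpha]_\sigma,\qquad I=\{r,r^2,sr,sr^2\},
\]
for every prime element $\alpha\mid p$ of $M$.

Let $\sigma$ be one of the three involutions in $I$, with fixed field $E$, and let $\alpha$ be odd and coprime to $\sigma(\alpha)$. We show that $[\alpha]_\sigma$ depends only on $\alpha\bmod16$; compare \cite[Section 12]{FIMR} and \cite[Section 6]{KM}. We have $M=E(\delta)$ and $\sigma(\delta)=-\delta$, where $\delta=i$ if $\sigma=sr$ and $\delta=\sqrt{1+i}$ otherwise. If $\alpha=x+y\delta\equiv1\bmod16$, with $x,y\in E$, then $x\equiv1\bmod8$ and
\[
[\alpha]_\sigma=\leg{2x}\alpha_M=\leg\alpha x_M=\leg{-\delta^2}x_E=1 .
\]
The last step is trivial if $\delta=i$, and otherwise it is reciprocity in the totally complex field $E$. For general $\alpha$, apply \eqref{spinmult} with a large prime $\beta$ of degree one such that $\alpha\beta\equiv1\bmod16$.

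Let $\mathcal U$ be the unit group of the completion of $M$ at $2$. By the above and Proposition~\ref{identity},
\[
\eta_0(\alpha)=\leg{\sqrt{1+i}}\alpha[\alpha]_{r^2}[\alpha]_{sr}[\alpha]_{sr^2}\,\eta(\alpha)
\]
extends to a locally constant function on $\mathcal U$. It equals $e_p[w(\alpha)]$ at the prime elements of degree one, which are dense in $\mathcal U$. So $\eta_0$ is invariant under $r^2$, and under multiplication by global units of norm $1$ to $K$. By \eqref{spinmult}, \eqref{etamult} and density,
\[
\eta_0(\alpha\beta)=\eta_0(\alpha)\eta_0(\beta)\,\varepsilon(w(\alpha),w(\beta))\prod_{\sigma\in I}\hs{\sigma(\alpha),\beta}\qquad(\alpha,\beta\in\mathcal U).
\]
Since $\Gal(M/\Q)$ is the disjoint union of $I$ and $Ir^2$, we find that
\[
\eta_0(\alpha\beta)\,\eta_0(r^2(\alpha)\beta)=\hs{\N_{M/\Q}\alpha,\beta}=1,
\]
because odd norms from $K$ are congruent to $1$ modulo $8$.

By Hilbert's Theorem 90, the elements of $\mathcal U$ of norm $1$ to $K$ are generated by the $\alpha/r^2(\alpha)$ with $\alpha\in\mathcal U$ and by $\theta/r^2(\theta)$, where $\theta$ generates the prime of $M$ above $2$. The latter quotient is a global unit. Hence $\eta_0(\alpha)=\varphi(w(\alpha))$ for a locally constant function $\varphi$ on the open subgroup $w(\mathcal U)$. Extend $\varphi$ by zero.

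If $p$ splits completely in $M$, then $w=w(\alpha)$ for some prime $\alpha$ by \eqref{units}, and the formula follows. Otherwise $\hs{1+i,w}_K=((1+i)/w)_K=-1$. Then $w$ is not a local norm, and both sides vanish.
\end{proof}

Theorem~\ref{T2} follows from Proposition~\ref{descent} and from Proposition~\ref{main} with $\nu=1$.

For Theorem~\ref{T3}, note that $e_p$ is supported on primes that split completely in $K$. In case (i), base change to $K$ \cite{Lan} turns the newform into a cuspidal representation of $\GL_2$ or a sum of two unitary Hecke characters, with eigenvalue $c(p)$ at each of the four primes above $p$. The Ramanujan conjecture holds by the theorems of Deligne and Deligne--Serre. In case (ii), expand the restriction of $c$ to $\Gal(EK/K)$ in irreducible characters. Each of them is linear or is induced from a linear character of a subgroup of index $2$, and so it is automorphic by class field theory and \cite[\S12]{JL}. In both cases Theorem~\ref{T2} applies.\qed

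\end{document}
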